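\documentclass{article}
\usepackage{amssymb,amsmath}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{prp}[thm]{Proposition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\K}{\mathbf{H}}
\newcommand{\OC}{\mathbf{O}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Real}{\operatorname{Re}}

\begin{document}

\title{Lattices and the complex octonions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The complex octonions of norm one form a nonassociative analogue of $SL(2,\C)$. We classify its compact quotients: up to a finite covering they are the unit spinor bundles of compact hyperbolic seven-manifolds. This follows by triality from a rigidity theorem for the twistor fibration of an even-dimensional sphere.
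\end{abstract}

\section{Introduction}

The group $SL(2,\C)$ is both the spin group of Minkowski space and the quadric $S^3_{\C}$ of complex quaternions of norm one. Over the octonions the group law is lost, but the Lorentz groups remain. Hitchin \cite{Hit} used twistors to construct substitutes $SL(2,\OC)\cong Spin(9,1)/G_2$ and $SU(1,1,\OC)\cong Spin(8,1)/G_2$ for the missing groups. The next term in this sequence, $Spin(7,1)/G_2$, is the quadric $S^7_{\C}$ of complex octonions of norm one. Here the left and right multiplications generate $SO(8,\C)$, which has twice the dimension of $Spin(7,1)$. So one may ask whether the Lorentz group is a convenient choice or is forced on us.

We answer this by finding the lattices, by which we mean the subgroups of $O(8,\C)$ acting properly discontinuously on $S^7_{\C}$ with compact quotient. Theorem \ref{oct} states that each of them has a subgroup of finite index which is conjugate to a cocompact lattice in $Spin(7,1)$. We deduce it from a result in all even dimensions $n\ge 4$, Theorem \ref{main}: an Anosov subgroup of $O(n+2,\C)$ which has the largest possible cohomological dimension, namely $n+1$, is conjugate to a cocompact lattice in $O(n+1,1)$. For $n=4$ and $n=8$ this characterizes the cocompact lattices of $SL(2,\K)$ and $Spin(9,1)$. The group is not assumed to be isomorphic to a lattice in any Lie group, and no regularity is assumed of its limit set.

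That $S^7_{\C}$ has compact quotients was discovered by Kobayashi and Yoshino \cite{KY}. Kassel, Morita and Tholozan \cite{KMT} proved that, up to local isomorphism, no other complex symmetric space of a simple group has any, so our theorem completes the classification for all such spaces. The quaternionic case is quite different, for Ghys \cite{Ghys} found deformations of quotients of $SL(2,\C)$ (see \cite{GK} for the general description). Weil's local rigidity theorem rules out deformations of the known quotients of $S^7_{\C}$. It says nothing about quotients by other groups, which do exist for the neighbouring space $SO(2n,2)/U(n,1)$ \cite{MST}.

Our starting point is the theorem of Kassel and Tholozan \cite{KT} that the lattices are Anosov groups. The limit set is then the base of a continuous twistor fibration. We use the volume of twistor space to bound its area, and a period integral to show that holomorphic volume forms do not all vanish on it. The two facts together force the limit set to be a round sphere. The corresponding problem for the real quadric of signature $(8,7)$ is not settled here.

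\section{Twistors}
\subsection{The complex quadric}

Throughout, $n=2m\ge 4$. Let $V=\C^{n+2}$ with its standard bilinear form $(u,v)$ and Hermitian norm $\vert v\vert$, and put $G=O(n+2,\C)$ and $K=O(n+2)$. The null lines form a quadric $Q$ of complex dimension $n$, on which $K$ acts by holomorphic isometries. We represent points of $Q$ by unit vectors, so that $\vert(u,v)\vert$ is defined for $u,v\in Q$.

Choose a unitary basis $e_0,\dots,e_m,f_0,\dots,f_m$ with $f_i=\bar e_i$. The only nonzero products are then $(e_i,f_i)=1$. For $z=\sum_1^m (x_ie_i+y_if_i)\in\C^n$ put $q(z)=(z,z)=2\sum x_iy_i$. Stereographic projection
$$z\mapsto [e_0+z-\tfrac12q(z)f_0]$$
identifies $\C^n$ with the points of $Q$ which are not orthogonal to $\infty=[f_0]$. Two points $z,z'$ are orthogonal exactly when $q(z-z')=0$. Any non-orthogonal pair of points can be moved by $G$ to $0,\infty$. The stabilizer of these two points acts on $\C^n$ by complex rotations and dilations, and exchanging $e_0$ with $f_0$ gives the \emph{inversion} $z\mapsto -2z/q(z)$.

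Let $Z$ be the space of projective $m$-planes in $Q$. It has two components, each of real dimension $m(m+1)$. The planes through a given point form a submanifold of dimension $m(m-1)$ which meets both components. Local coordinates $(A,b)$ on $Z$ are given by the planes
$$p_A(x,y)\equiv x-Ay=b$$
where $A$ is a skew-symmetric $m\times m$ matrix and $b\in\C^m$.

A real form of $V$ of signature $(n+1,1)$ determines a \emph{round sphere} $S^n\subset Q$, its set of real null lines. Each plane meets it in a single point, and this defines the twistor fibration $Z\rightarrow S^n$. For $n=4$ each component gives the familiar map $\C{\rm P}^3\rightarrow S^4$.

\subsection{Anosov groups}

Any $g\in G$ can be written as $g=\kappa a\kappa'$ with $\kappa,\kappa'\in K$ and
$$ae_i=e^{\lambda_i}e_i,\qquad af_i=e^{-\lambda_i}f_i,\qquad \lambda_0\ge\lambda_1\ge\dots\ge\lambda_m\ge0.$$
The $\pm\lambda_i(g)$ are the logarithms of the singular values, so they change by a bounded amount when $g$ is multiplied on either side by an element of a compact set. If $D$ is the diagonal matrix with entries $e^{\lambda_1},\dots,e^{\lambda_m}$, then $a$ acts on $\C^n$ by
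\begin{equation}
a(x,y)=e^{-\lambda_0}(Dx,D^{-1}y).
\label{act}
\end{equation}
When $\lambda_0>\lambda_1$ the point $U(g)=[\kappa e_0]\in Q$ is well defined, being the top eigenline of $gg^*$. Since $U(g^{-1})=[\kappa'^{-1}f_0]$, the $e_0$-component of $\kappa'v$ has modulus $\vert(U(g^{-1}),v)\vert$, and so
\begin{equation}
\vert gv\vert\ge e^{\lambda_0(g)}\vert(U(g^{-1}),v)\vert.
\label{expand}
\end{equation}

\begin{definition}
A finitely generated subgroup $\Gamma\subset G$, with word length $\vert\gamma\vert$, is \emph{Anosov} if there are $c,C>0$ such that $\lambda_0(\gamma)-\lambda_1(\gamma)\ge c\vert\gamma\vert-C$ for all $\gamma\in\Gamma$.
\end{definition}

These are usually called projective Anosov groups. The property is preserved by conjugation and by passing to subgroups of finite index. We use the following facts from \cite{KLP},\cite{BPS}.
\begin{itemize}
\item The group $\Gamma$ is word hyperbolic, and its boundary embeds equivariantly in $Q$. The image is the \emph{limit set} $\Lambda$.
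\item Distinct points of $\Lambda$ are never orthogonal.
\item If $\gamma_i\rightarrow u\in\Lambda$ in the compactification $\bar\Gamma=\Gamma\cup\Lambda$, then $U(\gamma_i)\rightarrow u$.
\end{itemize}
A standard consequence is that for each $r$ there is a constant $C_r$ such that
\begin{equation}
\lambda_0(\gamma\eta)\ge\lambda_0(\gamma)+\lambda_0(\eta)-C_r\quad\mbox{whenever}\quad\vert\gamma\eta\vert\ge\vert\gamma\vert+\vert\eta\vert-r.
\label{add}
\end{equation}
This is clear if $\gamma$ or $\eta$ lies in a given finite set. The condition bounds the Gromov product of $\gamma^{-1}$ and $\eta$, so they cannot converge to the same point of $\Lambda$. Hence $\vert(U(\gamma^{-1}),U(\eta))\vert$ is bounded below when both are long, and (\ref{add}) follows from (\ref{expand}).

\subsection{The fibration}

By Bestvina and Mess \cite{BM} the virtual cohomological dimension of $\Gamma$ is $\vcd\Gamma=\dim\Lambda+1$. The argument which follows is the one used for Grassmannians by Canary and Tsouvkas \cite{CT}.

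\begin{prp}\label{fib}
If $\Gamma\subset G$ is Anosov then $\vcd\Gamma\le n+1$. If equality holds, then $\Lambda$ is homeomorphic to $S^n$ and each plane in $Z$ meets it exactly once.
\end{prp}
\begin{prf}
Any two points of a plane are orthogonal, so a plane meets $\Lambda$ at most once. We may assume that $\infty\in\Lambda$. Then $\Lambda\backslash\{\infty\}$ lies in $\C^n$ and $p_0$ maps it injectively to $\C^m=\R^n$. It is a countable union of compact sets, each embedded by $p_0$, and so $\dim\Lambda\le n$.

If equality holds, the image of one of these compact sets contains an open ball. By injectivity the whole inverse image of the ball lies in that compact set, so it is an open subset of $\Lambda$ homeomorphic to $\R^n$. The boundary of a hyperbolic group with such an open subset is a sphere \cite[Theorem 4.4]{KB}. The pairs consisting of a point of $\Lambda$ and a plane through it now form a closed manifold of dimension $2m+m(m-1)=\dim Z$. It injects into $Z$ and meets both components, so by invariance of domain it is the whole of $Z$.
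\end{prf}

In the case of equality, then, $\Gamma$ preserves a continuous fibration $Z\rightarrow S^n$. We have to show that it is the twistor fibration of a round sphere.

\section{The limit sphere}

In this section and the next, $\Gamma$ is Anosov and $\vcd\Gamma=n+1$. A subgroup of finite index has the same limit set, so by Selberg's lemma we may suppose that $\Gamma$ is torsion-free and preserves the orientation of $\Lambda$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Area}

Define
$$J=2\sum_{i=1}^m(\lambda_0-\lambda_i)=n\lambda_0-2(\lambda_1+\dots+\lambda_m).$$
Then $e^{-J}$ is the largest factor by which the linear map (\ref{act}) multiplies real $n$-dimensional area. This type of functional was used by Pozzetti, Sambarino and Wienhard \cite{PSW} for limit sets already known to be Lipschitz. In our situation the largest factor is attained on a null $m$-plane, which means that it can be measured on twistor space.

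\begin{prp}\label{area}
The sums $\sum_{\vert\gamma\vert=k}e^{-J(\gamma)}$ are bounded independently of $k$.
\end{prp}
\begin{prf}
Take two disjoint closed $n$-discs $B_1,B_2\subset\Lambda$, with disjoint neighbourhoods $N_1,N_2$ in $\bar\Gamma$. For each $\gamma$ choose $i$ with $\gamma^{-1}\notin N_i$ and put $B_\gamma=B_i$. The geodesics from $\gamma^{-1}$ to $B_\gamma$ pass within a bounded distance of $1$, so those from $1$ to $\gamma B_\gamma$ pass within a bounded distance of $\gamma$. It follows that a point of $\Lambda$ lies in a bounded number of the sets $\gamma B_\gamma$ with $\vert\gamma\vert=k$.

Let $Z_\gamma\subset Z$ be the set of planes which meet $\gamma B_\gamma$. A plane meets $\Lambda$ only once, so these sets also have bounded overlap. It is therefore enough to show that, for a $K$-invariant volume form on $Z$ and all but finitely many $\gamma$, the volume of $Z_\gamma$ is at least $ce^{-J(\gamma)}$.

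Write $\gamma=\kappa a\kappa'$. Apart from finitely many $\gamma$, the function $\vert(U(\gamma^{-1}),u)\vert$ has a uniform positive lower bound for $u\in B_\gamma$. Thus $\kappa'B_\gamma$ lies in a fixed closed ball $B\subset\C^n$. By $K$-invariance we may replace $Z_\gamma$ by the set of planes which meet $a\kappa'B_\gamma$. From (\ref{act}), the plane $(A,b)$ does so if
\begin{equation}
b\in e^{-\lambda_0}D\,p_{A'}(\kappa'B_\gamma),\qquad A'=D^{-1}AD^{-1}.
\label{planes}
\end{equation}
Restrict to $\Vert A\Vert\le1$. Then $\Vert A'\Vert\le 1$ and $b$ is bounded, so the volume form is comparable with Lebesgue measure in $(A,b)$.

The pairs $(\kappa',A')$ with $\kappa'B_i\subset B$ and $\Vert A'\Vert\le1$ form a compact set. For each of them $p_{A'}\kappa'$ embeds the disc $B_i$ in $\R^n$, because the fibres of $p_{A'}$ are null planes. Such an embedding covers some ball with degree $\pm1$, and all nearby maps then cover a fixed smaller ball. So the measure of $p_{A'}(\kappa'B_\gamma)$ is uniformly bounded below. The real determinant of $e^{-\lambda_0}D$ on $\C^m$ is $e^{-J}$, and integrating (\ref{planes}) over $A$ gives the result.
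\end{prf}

\subsection{The fundamental cycle}

We want to integrate forms over $\Lambda$, and for this we need two facts about integral currents \cite[Theorems 27.3 and 11.6]{Sim}. First, a sequence of integral cycles of bounded mass in $Q$ has a subsequence converging weakly to an integral cycle $T$. Secondly, $T$ has a tangent plane at almost every point for its mass measure $\Vert T\Vert$. This means that, in coordinates centred at the point, the rescalings of $\Vert T\Vert$ converge to a positive multiple of Lebesgue measure on a real $n$-plane.

Given $T$, define its \emph{holomorphic volume} to be the measure $\mu$ whose value on an open set is the supremum of $\vert T(\omega)\vert$ over smooth forms $\omega$ of type $(n,0)$ supported there, with $\vert\omega\vert\le1$. Clearly $\mu\le C\Vert T\Vert$. Define also the \emph{shadow} $S(\gamma)\subset\Lambda$ to be the closed set of endpoints of geodesic rays from $1$ through $\gamma$.

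\begin{prp}\label{cycle}
There is an integral $n$-cycle $T$ supported on $\Lambda$ such that
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item $T(\omega)=\langle[\omega],[\Lambda]\rangle$ for each closed $n$-form $\omega$ defined near $\Lambda$,
\item $\mu(S(\gamma))\le Ce^{-n\lambda_0(\gamma)}$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{prp}
\begin{prf}

\noindent (i) Let $R$ be a contractible Rips complex for $\Gamma$. Its vertices are the elements of $\Gamma$ and its simplices are the sets of diameter at most $d$. By \cite{BM}, $\Lambda$ is the boundary of a contractible compactification $\bar R$, the connecting map $H^n(\Lambda)\rightarrow H^{n+1}_c(R)$ is an isomorphism, and $\Gamma$ is an orientable Poincar\'e duality group of dimension $n+1$. Its fundamental class lifts to a $\Gamma$-invariant, locally finite simplicial cycle $M$ in $R$, dual to the generator of $H^{n+1}_c(R)$.

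Let $M_k$ be the part of $M$ formed by simplices all of whose vertices have length at most $k$. The cycle $\partial M_k$ has uniformly bounded coefficients and its vertices satisfy $k-d\le\vert\gamma\vert\le k$. By the definition of the connecting map, a cohomology class on a neighbourhood of $\Lambda$ in $\bar R$ takes the same value on $\partial M_k$, for large $k$, as on $\Lambda$ suitably oriented.

Extend $\gamma\mapsto\gamma K$ to an equivariant piecewise smooth map $\phi:R\rightarrow G/K$. The map $U$ is smooth on the part of $G/K$ where $\lambda_0>\lambda_1$, so $U\phi$ is defined outside a compact set. To estimate the derivative of $U$ it suffices by $K$-equivariance to work at $aK$. Represent $gK$ by $gg^*$, so that a tangent vector at $a^2$ is $aYa$ with $Y$ Hermitian, and its invariant length is $\Vert Y\Vert$. If $v\ne e_0$ is a basis vector with $av=e^tv$, then the first variation of the top eigenline has $v$-component
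$$\frac{e^{\lambda_0+t}}{e^{2\lambda_0}-e^{2t}}\langle Ye_0,v\rangle=\frac{\langle Ye_0,v\rangle}{2\sinh(\lambda_0-t)}.$$
So when $\lambda_0-\lambda_1\ge1$ we have
\begin{equation}
\vert U^*dx_i\vert\le Ce^{-\lambda_0+\lambda_i},\qquad\vert U^*dy_i\vert\le Ce^{-\lambda_0-\lambda_i}.
\label{deriv}
\end{equation}
The images of distant simplices are therefore small, and $U\phi$ extends continuously by the identity on $\Lambda$. Moreover an $n$-simplex with vertex $\gamma$ is mapped with area at most $Ce^{-J(\gamma)}$. By Proposition \ref{area} the integral cycles $T_k=(U\phi)_*\partial M_k$ have bounded mass. The limit $T$ of a subsequence is supported on $\Lambda$ and satisfies (i).

\noindent (ii) A form of type $(n,0)$ contains each $dx_i$ and each $dy_i$ exactly once, so in (\ref{deriv}) the terms $\lambda_1,\dots,\lambda_m$ cancel. Its integral over the image of a simplex with vertex $\gamma$ is thus at most $Ce^{-n\lambda_0(\gamma)}$ times its supremum there. Consider the measures
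$$\nu_k=\sum_{k-d\le\vert\gamma\vert\le k}e^{-n\lambda_0(\gamma)}\delta_\gamma$$
on $\bar\Gamma$. They have bounded mass since $n\lambda_0\ge J$. Along a further subsequence they converge to a measure $\nu$, and $\mu\le C\nu$.

By hyperbolicity there is an $r$, independent of $\gamma$, such that $S(\gamma)$ has an open neighbourhood $W\subset\bar\Gamma$ in which every group element $\gamma\eta$ satisfies $\vert\gamma\eta\vert\ge\vert\gamma\vert+\vert\eta\vert-r$. For the elements which contribute to $\nu_k(W)$, the length $\vert\eta\vert$ takes at most $d+r+1$ values. From (\ref{add}) and Proposition \ref{area} we get $\nu_k(W)\le Ce^{-n\lambda_0(\gamma)}$, and the same bound follows for $\nu(W)$.
\end{prf}

\subsection{The holomorphic volume}

The estimate (ii) is of no use if $\mu$ vanishes, as it would on a complex subvariety. We exclude this by a period calculation.

\begin{prp}\label{nonzero}
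The measure $\mu$ is not zero.
\end{prp}
\begin{prf}
Take $\gamma\ne1$ in $\Gamma$ and use coordinates in which its repelling and attracting points on $\Lambda$ are $0$ and $\infty$. Then $\gamma$ acts linearly on $\C^n$ and multiplies $q$ by a constant. The set $\Lambda^*=\Lambda\backslash\{0,\infty\}\cong S^{n-1}\times\R$ is simply connected and $q$ does not vanish on it. So there is a holomorphic branch $w=\log q$ on a neighbourhood of $\Lambda^*$.

Let $E$ be the Euler vector field of $\C^n$ and $dz$ the standard holomorphic volume form. Then
$$\sigma=q^{-m}\,i_E\,dz$$
is a closed holomorphic $(n-1)$-form on $q\ne0$. We first show that it has a nonzero period on $\Lambda^*$. The map $p_0$ is a homeomorphism from a neighbourhood of $0$ in $\Lambda$ to one in $\C^m$. Let $\Sigma$ be the inverse image of a small sphere about the origin. The homotopy $e^{-tw/2}z$, for $0\le t\le 1$, takes place in $q\ne0$ and moves $\Sigma$ into the affine quadric $q=1$. Since $p_0$ maps $q\ne0$ to $\C^m\backslash\{0\}$ and has degree $\pm1$ on $\Sigma$, the resulting homology class is nonzero. But the affine quadric retracts to its real sphere, on which $\sigma$ is a nonzero multiple of the volume form. So $\langle[\sigma],[\Sigma]\rangle\ne0$.

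Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and put $\chi_s(z)=\chi(\vert z\vert/s)$. Then $d\chi_s\wedge\sigma$ is a closed form near $\Lambda$. By Proposition \ref{cycle} and the Mayer--Vietoris sequence,
\begin{equation}
T(d\chi_s\wedge\sigma)=\pm\langle[\sigma],[\Sigma]\rangle\ne0
\label{period}
\end{equation}
independently of $s$.

On $\Lambda^*$ we have $w(\gamma z)=w(z)+\ell$ for a constant $\ell$, and $\Real\ell>0$ because $\gamma^{-j}z\rightarrow0$ as $j\rightarrow\infty$. Define
$$h=\Phi(w/\ell),\qquad \Phi(t)=\frac1{\sqrt\pi}\int_{-\infty}^te^{-u^2}du.$$
Since $\Phi$ is entire, $d(h\sigma)$ is of type $(n,0)$. Suppose that $\mu=0$. Evaluating $T$ on the exterior derivative of $(\chi_s-\chi_{1/s})h\sigma$ then gives
\begin{equation}
T(h\,d\chi_s\wedge\sigma)=T(h\,d\chi_{1/s}\wedge\sigma).
\label{stokes}
\end{equation}

Now $\Lambda^*$ is the union of the translates $\gamma^jF$ of a compact set, and these tend to $0$ as $j\rightarrow-\infty$ and to $\infty$ as $j\rightarrow+\infty$. On $\gamma^jF$ the functions $\vert z\vert$, $\vert q\vert$ and their reciprocals are at most $C^{\vert j\vert+1}$, since $\gamma$ is linear. A bound of the same kind therefore holds there for the norm of $d\chi_s\wedge\sigma$ in the metric of $Q$, uniformly in $s$. On the other hand $w/\ell-j$ is bounded on $\gamma^jF$, and so
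$$\vert h\vert\le Ce^{-j^2/2}\quad(j\le0),\qquad\vert1-h\vert\le Ce^{-j^2/2}\quad(j\ge0).$$
Let $s\rightarrow0$. As $T$ has finite mass and is supported on $\Lambda$, the left hand side of (\ref{stokes}) tends to zero and the right hand side to the nonzero number (\ref{period}). This is a contradiction.
\end{prf}

\section{The Lorentz group}
\subsection{A tangent plane}

The map (\ref{act}) multiplies area by as much as $e^{-J}$, but holomorphic volume only by $e^{-n\lambda_0}$. Since $T$ has finite area and nonzero holomorphic volume, the two factors must stay comparable somewhere. At such a point we can magnify, in the manner of Mostow's proof of rigidity \cite{Mos}.

\begin{prp}\label{flat}
There are an element $g\in G$ and a real $n$-dimensional subspace $P\subset\C^n$ such that $g\Lambda=P\cup\{\infty\}$.
\end{prp}
\begin{prf}
By Propositions \ref{cycle} and \ref{area},
$$\int\sum_{\vert\gamma\vert=k}e^{2\lambda_1(\gamma)}1_{S(\gamma)}\,d\mu\le C\sum_{\vert\gamma\vert=k}e^{2\lambda_1(\gamma)-n\lambda_0(\gamma)}\le C\sum_{\vert\gamma\vert=k}e^{-J(\gamma)}\le C.$$
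By Fatou's lemma the lower limit of the integrand is finite $\mu$-almost everywhere. Since $0\ne\mu\le C\Vert T\Vert$, there is a point of $\Lambda$ where this holds and where $T$ also has a tangent plane. A geodesic ray to this point contains a sequence $\gamma_i$, leaving every finite set, on which $\lambda_1,\dots,\lambda_m$ are bounded.

Conjugate $\Gamma$ so that this point is $0$ and another point of $\Lambda$ is $\infty$. This changes the $\lambda$'s by a bounded amount. Let $P\subset\C^n$ be the tangent plane, put $t_i=e^{\lambda_0(\gamma_i)}$, and let $\delta_i\in G$ be the dilation $z\mapsto z/t_i$. It multiplies $e_0$ by $t_i$ and $f_0$ by $t_i^{-1}$, and fixes the other basis vectors. We claim that $\gamma_i^{-1}\delta_i$ is bounded, and check this on the basis.

Clearly $\vert\gamma_i^{-1}f_0\vert\le t_i$. Since $U(\gamma_i)\rightarrow[e_0]$, (\ref{expand}) also gives $\vert\gamma_i^{-1}f_0\vert\ge ct_i$. The $\gamma_i$ lie within a bounded distance of a geodesic from $\infty$ to $0$, so the points $\gamma_i^{-1}0$ and $\gamma_i^{-1}\infty$ of $\Lambda$ stay apart. As $(\gamma_i^{-1}e_0,\gamma_i^{-1}f_0)=1$, it follows that $\vert\gamma_i^{-1}e_0\vert\,\vert\gamma_i^{-1}f_0\vert\le C$, and so
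$$\vert\gamma_i^{-1}e_0\vert\le C/t_i.$$
Now write $\gamma_i=\kappa a\kappa'$. The eigenvalues of $a^{-1}$ on the basis vectors other than $e_0$ are bounded below. The last inequality therefore shows that $[\kappa^{-1}e_0]$, and hence $[\kappa e_0]$, is within distance $C/t_i$ of $[e_0]$. If $v$ is one of the remaining basis vectors, the $f_0$-component of $\kappa^{-1}v$ is $(v,\kappa e_0)=O(1/t_i)$. The eigenvalues of $a^{-1}$ on the basis vectors other than $f_0$ are bounded above, so $\vert\gamma_i^{-1}v\vert\le C$. This proves the claim.

Passing to a subsequence, $\delta_i^{-1}\gamma_i$ converges to some $g\in G$, and so the magnified sets $\delta_i^{-1}\Lambda=\delta_i^{-1}\gamma_i\Lambda$ converge to $g\Lambda$. They all contain $\infty$. By the definition of a tangent plane, each point of $P$ is a limit of points in them. Thus $g\Lambda\supset P\cup\{\infty\}$. The map $p_0$ is injective on $g\Lambda\backslash\{\infty\}$. Its restriction to $P$ is then an injective linear map to $\R^n$, hence surjective, so $g\Lambda$ has no other points.
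\end{prf}

\subsection{The real structure}

We can now drop the assumptions made at the beginning of Section 3.

\begin{thm}\label{main}
Let $n\ge4$ be even and let $\Gamma\subset O(n+2,\C)$ be Anosov. Then $\vcd\Gamma\le n+1$, with equality if and only if $\Gamma$ is conjugate to a cocompact lattice in $O(n+1,1)$.
\end{thm}
\begin{prf}
The inequality is Proposition \ref{fib}, and a cocompact lattice gives equality. Conversely, suppose that equality holds. By Proposition \ref{flat} we may assume that $\Lambda=P\cup\{\infty\}$. This is a smooth submanifold away from $\infty$, and so at $\infty$ too, because $\Gamma$ does not fix that point. Applying the inversion, the set
$$P'=\{z/q(z):z\in P\backslash\{0\}\}\cup\{0\}$$
is a smooth submanifold near $0$. It is invariant under real scalars, so it is a real linear subspace.

The form $q$ has no zeros on $P\backslash\{0\}$. A theorem of Finsler and Calabi \cite{Cal} states that two real quadratic forms in at least three variables, with no common nontrivial zero, have a positive definite linear combination. After a complex dilation we therefore have $q=\alpha+i\beta$ on $P$, with $\alpha,\beta$ real and $\alpha$ positive definite. Since $q(iz)=-q(z)$, it follows that $P\cap iP=0$, so $\C^n=P\oplus iP$. The nonzero elements of $P'$ are the vectors
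$$z-i\frac{\beta(z)}{\alpha(z)}z,\qquad z\in P\backslash\{0\}.$$
Thus $z\mapsto(\beta(z)/\alpha(z))z$ is linear. Every vector is an eigenvector, so $\beta/\alpha$ is constant. After a further dilation, $q$ is real and positive definite on $P$, and $\Lambda$ is the round sphere of the real form $V_{\R}=\R e_0\oplus P\oplus\R f_0$.

Let $\tau$ be complex conjugation with respect to $V_{\R}$. If $\gamma\in\Gamma$ then $\gamma\tau\gamma^{-1}\tau$ is complex linear and fixes each point of $\Lambda$, so it is a scalar. Hence $\gamma V_{\R}=tV_{\R}$ for some $t\in\C^*$. The bilinear form on this space is real of signature $(n+1,1)$, which forces $t$ to be real. So $\Gamma\subset O(n+1,1)$. It is discrete and $\vcd\Gamma$ is the dimension of hyperbolic $(n+1)$-space, so it is cocompact.
\end{prf}

\begin{rmk}
For $n=2$ the limit set is the graph of a homeomorphism of $\C{\rm P}^1$ and the corresponding statement is Mostow's theorem for three-manifolds. There is then one more possibility, a lattice in $SO(3,\C)$, for which $\Lambda$ is a conic and $\mu=0$. What fails in Proposition \ref{nonzero} is the existence of $\log q$.
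\end{rmk}

\begin{rmk}
For $n=4$ we have $Spin(6,\C)\cong SL(4,\C)$, and the Anosov condition is a gap between the second and third singular values on $\C^4$. The theorem says that such a group, if its cohomological dimension is five, preserves a quaternionic structure on $\C^4$ up to a scalar. For $n=8$ it recovers in the same way the real structure on the sixteen-dimensional twistor space ${\mathbf T}$ from which $SL(2,\OC)$ is built in \cite{Hit}.
\end{rmk}

\section{The complex octonions}

We now take $n=6$. The group $Spin(8,\C)$ has three eight-dimensional representations $V,S^+,S^-$. Each has an invariant quadratic form, and they are permuted by triality. The real form $\R^{7,1}\subset V$ defines a subgroup $Spin(7,1)$, for which $S^+$ is the space of twistors on $S^6$. We identify $S^+$ with $\OC\otimes\C$ and put
$$S^7_{\C}=\{\psi\in S^+:(\psi,\psi)=1\}\cong SO(8,\C)/SO(7,\C).$$
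The group $Spin(7,1)$ acts transitively on this quadric with stabilizer $G_2$ \cite{KY}. Since $Spin(7)/G_2$ is the sphere of unit spinors, $S^7_{\C}$ is the unit spinor bundle of hyperbolic space $Spin(7,1)/Spin(7)$. In the next statement $Spin(7,1)$ is regarded as a subgroup of the orthogonal group of $S^+$.

\begin{thm}\label{oct}
A subgroup $\Gamma\subset O(8,\C)$ acts properly discontinuously on $S^7_{\C}$ with compact quotient if and only if it has a subgroup of finite index which is conjugate to a cocompact lattice in $Spin(7,1)$. In particular, every compact quotient of $S^7_{\C}$ is finitely covered by the unit spinor bundle of a compact hyperbolic spin seven-manifold.
\end{thm}
\begin{prf}
Sufficiency is the observation of \cite{KY}: the action of $Spin(7,1)$ is transitive with compact stabilizer.

Conversely, $\Gamma$ is finitely generated, so by Selberg's lemma it has a subgroup of finite index which is the isomorphic image of a torsion-free subgroup $\Gamma'\subset Spin(8,\C)$. This meets the centre trivially and so acts faithfully on all three representations. By \cite[Corollary 5.5]{Kob} its cohomological dimension is
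$$\dim SO(8,\C)/SO(8)-\dim SO(7,\C)/SO(7)=28-21=7.$$

Kassel and Tholozan \cite[Section 1.5.3 and Table 2, case III$_1$]{KT} prove that a group acting properly discontinuously and cocompactly on $SO(2p,\C)/SO(2p-1,\C)$, for $p\ge2$, is Anosov with respect to one of the two spinor nodes of the Dynkin diagram. This means that the corresponding simple root, evaluated on the Cartan projection of $\gamma$, is at least $c\vert\gamma\vert-C$. That root is the difference of the two highest weights of the corresponding half-spin representation.

Our quadric lies in $S^+$, so the two half-spin representations in question are $V$ and $S^-$. They are exchanged by conjugating with an element of $O(8,\C)$ of determinant $-1$. We may therefore assume that $\Gamma'$ acts on $V$ as an Anosov group in the sense of Definition 1. Its cohomological dimension is $n+1=7$, so by Theorem \ref{main} it is conjugate to a group acting on $V$ as a cocompact lattice in $O(7,1)$. The identity component of the inverse image of $O(7,1)$ in $Spin(8,\C)$ is $Spin(7,1)$, and this contains a subgroup of finite index of the conjugated group.
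\end{prf}

\begin{rmk}
By Borel's density theorem the whole of $\Gamma$ normalizes this copy of $Spin(7,1)$. The projection of $S^7_{\C}$ to hyperbolic space sends a point to the unique fixed point of its stabilizer $G_2$, so it is $\Gamma$-equivariant. If $\Gamma$ is torsion-free, the quotient itself is therefore fibred by real seven-spheres over a compact hyperbolic manifold. This is Tholozan's geometric fibration conjecture (see \cite{KMT}) for $S^7_{\C}$.
\end{rmk}

\begin{rmk}
A lattice in $Spin(7,1)$ lies in no proper complex algebraic subgroup of $SO(8,\C)$. So no such subgroup contains a group acting properly discontinuously and cocompactly on $S^7_{\C}$. For $SL(4,\C)$ this is shown in \cite{KT}. Taking $Spin(7,\C)$, we see that $Spin(7,\C)/G_2(\C)$, the double cover of the space of complex octonion multiplications with a given norm, unit and orientation, has no compact quotient.
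\end{rmk}

\begin{rmk}
Hitchin's space $SU(1,1,\OC)$ fibres over the real quadric $Spin(8,1)/Spin(7)$ in $\R^{8,8}$, and we expect the lattices of this quadric to come from $Spin(8,1)$ in the same way. The proof above does not extend to it. The volume of the fibration no longer bounds the area of the limit set, and we have no counterpart of the holomorphic volume.
\end{rmk}

\end{document}
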